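\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\title{Stable ergodicity of dense groups of isometries\\ on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{Def}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\maketitle

\begin{abstract}
Let $R_1,\ldots,R_m$ generate a dense subgroup of a compact connected semisimple Lie group $G$ acting on a closed manifold $M$, and let $f_1,\ldots,f_m$ be $C^k$ perturbations of the $R_i$. We prove that the closure of the group generated by the $f_i$ contains a conjugate of $G$. When $M$ is homogeneous, this group is therefore minimal and ergodic for the Lebesgue measure, whether or not it preserves a volume. Stable ergodicity was known for volume preserving perturbations of rotations of spheres. On spheres and symmetric spaces our results also hold for the semigroup generated by the $f_i$. Finally, we describe the perturbations whose Lyapunov exponents vanish, and show that the linearization theorem of Dolgopyat and Krikorian extends to a homogeneous space if and only if $G$ preserves no nontrivial foliation.
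\end{abstract}

\section{Statement of results}

\subsection{Perturbations of a dense subgroup of a compact group}

We study the group generated by diffeomorphisms $f_1,\ldots,f_m$ close to isometries $R_1,\ldots,R_m$ of a closed manifold. If the $R_i$ generate a dense subgroup of a transitive compact group, then they act minimally and ergodically. The problem is to decide whether the $f_i$ still do. On the circle the answer is negative, since rotations can be perturbed into periodic ones. Our aim is to show that it is always positive when the compact group is semisimple.

We first fix some notation. In the whole paper, $M$ is a closed connected manifold and $G$ is a compact connected semisimple Lie group acting smoothly on $M$. An element of $G$ and the diffeomorphism it induces are denoted by the same letter. By the Mostow--Palais theorem, we may assume that $M\subset\R^N$ and that $G$ acts by orthogonal matrices. We give $M$ the induced metric, with normalized volume $\vol$. For $u:M\to\R^N$ we set $\|u\|_k=\max_{j\leq k}\sup_M|\nabla^ju|$. The group $\Diff^k(M)$ carries the distance $d_k(f,f')=\|f-f'\|_k$, which is invariant under composition with $G$ on either side.

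\begin{Def}
A subset $\Gamma$ of $\Diff^k(M)$ is $\ep$-dense along $G$ if for every $g\in G$ there is $\gamma\in\Gamma$ with $d_k(\gamma,g)<\ep$. The action of $G$ has no invariant field if $0$ is the only $G$-invariant vector field on $M$.
\end{Def}

The second condition holds for $SO(d+1)$ acting on $S^d$ with $d\geq2$, for all symmetric spaces of compact type, and for all homogeneous spaces with nonzero Euler characteristic.

Let us recall what is known about the problem.
\begin{itemize}
\item For \emph{volume preserving} perturbations of rotations generating a dense subgroup of $SO(d+1)$, Dolgopyat and Krikorian \cite{DK} proved ergodicity on $S^d$ for even $d$. Zhang \cite{Zhang} proved transitivity for every $d\geq 2$, and DeWitt, Dolgopyat and Zhang \cite{DDZ} recently proved ergodicity for every $d\geq2$. In the same setting, B\'enard and Zhang \cite{BZ} classified the stationary measures. On rank one symmetric spaces, DeWitt and Dolgopyat \cite{DD} obtained ergodicity and mixing for an open and dense set of conservative perturbations, when $m\geq3$.
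\item Without volume preservation, Fakhari, Nassiri and Rajabzadeh \cite{FNR} proved stable ergodicity and robust minimality on $S^d$ for generators of a subgroup of $SL(d+1,\R)$ whose closure \emph{strictly} contains $SO(d+1)$. They point out that the conservative results do not give stable ergodicity among all diffeomorphisms. The dissipative results of \cite{BZ} are perturbations of systems with a gap between Lyapunov exponents, so they do not cover a neighborhood of the isometries either.
\end{itemize}
As far as we know, the problem was open for dissipative perturbations even on $S^2$, and for conservative perturbations on general homogeneous spaces.

Our first theorem says that the compact group itself survives the perturbation. The action is not assumed to be transitive.

\begin{thm}\label{main}
Let $k=160$. There are $\bar\ep,C>0$, depending only on the action of $G$, with the following property. If a subgroup $\Gamma$ of $\Diff^k(M)$ is $\ep$-dense along $G$ for some $\ep\leq\bar\ep$, then there is $h\in\Diff^2(M)$ with $d_2(h,\Id)\leq C\ep^{1/2}$ such that
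$$G\subset\overline{h\Gamma h^{-1}},$$
the closure being taken in $\Diff^2(M)$. If $\Gamma\subset\Diff^\infty(M)$, then $h$ is smooth and the closure can be taken in $\Diff^\infty(M)$.

If the action has no invariant field, the same holds for subsemigroups $\Gamma$, with an integer $k$ depending only on $\dim G$.
\end{thm}

\begin{rem}
We have not tried to lower the value $160$. The statement on semigroups fails for general actions. For instance, let $SO(3)$ act on the first factor of $S^2\times S^1$, and let $\varphi$ be a circle diffeomorphism close to $\Id$ with a hyperbolic fixed point. Then the closed semigroup generated by the maps $R\times\varphi$, $R\in SO(3)$, does not contain the identity.
\end{rem}

The second theorem answers the question raised above. A semigroup $\Gamma$ of diffeomorphisms is called \emph{minimal} if all its orbits are dense. It is called \emph{ergodic} if every measurable set $E$ such that $\gamma(E)\subset E$ modulo null sets, for all $\gamma\in\Gamma$, has zero or full Lebesgue measure.

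\begin{thm}\label{ergo}
Assume that $G$ acts transitively, and let $R_1,\ldots,R_m$ generate a dense subgroup of $G$. Let $k=160$. There is a neighborhood $\mathcal U$ of $(R_1,\ldots,R_m)$ in $\Diff^k(M)^m$ such that, for every $(f_1,\ldots,f_m)\in\mathcal U$, the group generated by the $f_i$ is minimal and ergodic. This group preserves at most one probability measure, and such a measure has a positive continuous density.

If the action has no invariant field, the same holds for the semigroup generated by the $f_i$, with $k$ depending only on $\dim G$.
\end{thm}

We do not know whether the last assertion holds for every transitive action.

From now on, $f$ denotes a random diffeomorphism taking the values $f_1,\ldots,f_m$, each with positive probability. A probability measure $\mu$ is stationary if $\E[f_*\mu]=\mu$.

\begin{cor}\label{stat}
In the setting of Theorem \ref{ergo}, if the $f_i$ preserve $\vol$, then $\vol$ is an ergodic stationary measure. In the setting of its last assertion, every stationary measure has full support, at most one of them is absolutely continuous, and that one is equivalent to $\vol$.
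\end{cor}

\begin{proof}
The first claim is the ergodicity of the group. The support of a stationary measure is mapped into itself by the $f_i$, so it is $M$. If the measure has a density, the same holds modulo null sets for the set where the density is positive, so this set has full measure. Finally, if $\mu\neq\mu'$ were both stationary and absolutely continuous, then $(\mu-\mu')_+$ would be a nonzero multiple of a stationary measure, with a density vanishing on a set of positive measure.
\end{proof}

The proof of Theorem \ref{main} starts from the KAM scheme used by Malicet \cite{Malicet} on the circle and by Dolgopyat and Krikorian \cite{DK} on spheres. In that scheme, one conjugates the system by the solution of an averaged cohomological equation. The part of the perturbation which survives is an obstruction, whose size is measured by a Lyapunov exponent, and the iteration stops when this exponent becomes too large. We perform the same kind of conjugation, but we treat the obstruction differently. To first order, it is an average of small elements of $\Gamma$. We show that, up to a $G$-invariant term which disappears in commutators, this average is approximated by a single element of $\Gamma$ of controlled length. Dividing by this element removes the obstruction, so the iteration never stops. No diophantine condition and no smoothing operator are needed.

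Several other ingredients have a history. Improving an almost morphism of a compact group by averaging goes back to Grove, Karcher and Ruh \cite{GKR} and Kazhdan \cite{Kazhdan}. Replacing an average by a short random sum is Maurey's empirical method \cite{Pisier}. Producing finer and finer elements from commutators is the principle of the Solovay--Kitaev algorithm \cite{DN}; see Breuillard and Gelander \cite{BG} for Lie groups and Ghys \cite{Ghys} for analytic diffeomorphisms. Our way of avoiding inverses is related to the one in \cite{SCHL}.

\subsection{Vanishing of the Lyapunov exponents}

The arguments of \cite{DK,DDZ} rest on a dichotomy: on a sphere, either the $f_i$ are simultaneously conjugated to rotations, or the stationary measures have a negative Lyapunov exponent. DeWitt \cite{DeWitt} corrected a step of \cite{DK} and extended this dichotomy to rank one symmetric spaces, using that the isometries act transitively on unit tangent vectors. Theorem \ref{main} allows us to treat all homogeneous spaces.

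We write $\lambda_-(\mu)$ for the smallest Lyapunov exponent of an ergodic stationary measure $\mu$. A \emph{metric flag} on $M$ is a sequence of smooth distributions $0=\mathcal D_0\subsetneq\cdots\subsetneq\mathcal D_l=TM$, together with a smooth Euclidean metric on each quotient $\mathcal D_j/\mathcal D_{j-1}$. A transitive action is \emph{primitive} if it preserves no smooth foliation with leaves of dimension strictly between $0$ and $\dim M$. This is the case for every irreducible symmetric space of compact type, and for $G/H$ whenever the Lie algebra of $H$ is a maximal subalgebra.

\begin{thm}\label{lyap}
Let $G$, $R_i$ and $\mathcal U$ be as in the first part of Theorem \ref{ergo}, with $\mathcal U$ small enough. For any tuple of smooth diffeomorphisms $(f_1,\ldots,f_m)\in\mathcal U$, exactly one of the following holds.
\begin{itemize}
\item[(a)] There is $c>0$ such that $\lambda_-(\mu)\leq-c$ for every ergodic stationary measure $\mu$.
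\item[(b)] The $f_i$ preserve a common metric flag, and all exponents of all stationary measures vanish.
\end{itemize}
If the action is primitive, then (b) holds if and only if there is $h\in\Diff^\infty(M)$ such that all the $hf_ih^{-1}$ are isometries of one $G$-invariant Riemannian metric.

If the action is not primitive, there are tuples satisfying (b), arbitrarily close to $(R_1,\ldots,R_m)$ in the $C^\infty$ topology, such that $f_1$ is not topologically conjugated to any Riemannian isometry.
\end{thm}

\begin{rem}
Thus the dichotomy fails on $S^2\times S^2$, or on $G$ acting on itself, although Theorem \ref{ergo} applies there. On the other hand, our method gives neither the spectral gap nor the equidistribution obtained in \cite{DDZ,BZ} for conservative perturbations on spheres.
\end{rem}

\section{Preliminaries}

We write $X\ll Y$ if $X\leq CY$ for a constant $C$ depending only on the action of $G$ on $M\subset\R^N$, and $X\ll_jY$ if $C$ may also depend on $j$. The group $G$ is given a bi-invariant metric and its Haar probability measure $dg$, and $e$ is its identity element.

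\subsection{Some $C^k$ estimates}

The group $G$ acts on maps $u:M\to\R^N$ by $g\cdot u=g\circ u\circ g^{-1}$. This action preserves the norms $\|\cdot\|_j$, and on vector fields it is the usual push-forward. Since the action on $M$ is smooth,
\begin{equation}\label{lip}
\|g\cdot u-g'\cdot u\|_0\ll \mathrm{dist}(g,g')\|u\|_1,\qquad d_j(g,g')\ll_j\mathrm{dist}(g,g').
\end{equation}
For a vector field $\zeta$, we denote by $\exp\zeta$ the map $x\mapsto\exp_x\zeta(x)$. We have $g\circ\exp\zeta\circ g^{-1}=\exp(g\cdot\zeta)$.

The first proposition collects classical estimates, and the second one concerns long compositions. Both are discussed in the appendix (Section \ref{app}).

\begin{prop}\label{classic}
There is $c_0>0$ such that the following holds for every $j\geq1$. Let $u\in C^j(M,\R^N)$, and let $\varphi=\Id+v$ be a $C^j$ map from $M$ to $M$ with $\|v\|_1\leq c_0$.
\begin{itemize}
\item[(i)] $\|u\|_l\ll_j\|u\|_0^{1-l/j}\|u\|_j^{l/j}$ for $0\leq l\leq j$.
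\item[(ii)] $\|u\circ\varphi\|_j\ll_j\|u\|_j+\|u\|_1\|v\|_j$ and $\|u\circ\varphi-u\|_0\ll\|u\|_1\|v\|_0$.
\item[(iii)] $\varphi$ is a diffeomorphism, $\|\varphi^{-1}-\Id\|_j\ll_j\|v\|_j$ and $\|\varphi^{-1}-\Id+v\|_0\ll\|v\|_1\|v\|_0$.
\item[(iv)] $\varphi=\exp\zeta$ for a unique small vector field $\zeta$. For $0\leq l\leq j$ we have $\|\zeta\|_l\ll_l\|v\|_l$, and $\|v-\zeta\|_0\ll\|v\|_0^2$. Conversely, $\|\exp\zeta-\Id\|_l\ll_l\|\zeta\|_l$ for every $C^j$ vector field with $\|\zeta\|_1\leq c_0$.
\end{itemize}
\end{prop}

\begin{prop}\label{long}
There is $c_1>0$ such that, if $\varphi_i=\Id+v_i$ $(1\leq i\leq L)$ are $C^j$ diffeomorphisms with $\sum\|v_i\|_1\leq c_1$, then $\varphi=\varphi_L\circ\cdots\circ\varphi_1$ satisfies
$$\|\varphi-\Id\|_j\ll_j\sum\|v_i\|_j,\qquad \Big\|\varphi-\Id-\sum v_i\Big\|_0\ll\Big(\sum\|v_i\|_0\Big)\Big(\sum\|v_i\|_1\Big).$$
The constants do not depend on $L$.
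\end{prop}

To first order, diffeomorphisms of the form $\exp\zeta\circ g$ compose like elements of the semidirect product
$$\mathcal G=\{(\zeta,g):\zeta\text{ continuous vector field},\ g\in G\},\qquad(\zeta,g)(\zeta',g')=(\zeta+g\cdot\zeta',gg').$$
The following lemma makes this precise.

\begin{lem}\label{words}
There is $c_2>0$ with the following property. Let $K\geq1$. For $1\leq i\leq L$, let $\sigma_i=\pm1$ and $F_i=\exp\zeta_i\circ g_i$, where $\|\zeta_i\|_j\leq\ep_j$ for $j\leq K$. Assume that $\ep_0\leq\ep_1\leq c_2/L$, and set
$$F=F_1^{\sigma_1}\circ\cdots\circ F_L^{\sigma_L},\qquad(\zeta,g)=(\zeta_1,g_1)^{\sigma_1}\cdots(\zeta_L,g_L)^{\sigma_L}.$$
Then $d_j(F,g)\ll_jL\ep_j$ for $j\leq K$, and $d_0(F,g)\ll\|\zeta\|_0+L^2\ep_0\ep_1$.
\end{lem}

\begin{proof}
Move all the elements of $G$ to the right, both in $\Diff(M)$ and in $\mathcal G$. This gives elements $x_i\in G$ such that
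$$F=\exp(x_1\cdot\zeta_1)^{\sigma_1}\circ\cdots\circ\exp(x_L\cdot\zeta_L)^{\sigma_L}\circ g,\qquad\zeta=\sum\sigma_i\,x_i\cdot\zeta_i.$$
By Proposition \ref{classic}, $\exp(x_i\cdot\zeta_i)^{\sigma_i}=\Id+v_i$ with $\|v_i\|_j\ll_j\ep_j$ and $\|v_i-\sigma_ix_i\cdot\zeta_i\|_0\ll\ep_0\ep_1$. We conclude by Proposition \ref{long}.
\end{proof}

\subsection{Cohomological equation}

We fix a family $(\zeta_g)_{g\in G}$ of $C^s$ vector fields, depending measurably on $g$, with $\|\zeta_g\|_s\leq\ep_s$. We set
$$\ell(g)=(\zeta_g,g)\in\mathcal G,\qquad\eta=\int_G\zeta_g\,dg.$$
A \emph{word} of length $L$ is a product of $L$ elements of the form $\ell(g)^{\pm1}$. It is \emph{positive} if no inverse occurs.

If $\ell$ were a morphism, $\eta$ would solve the cohomological equation $\zeta_a=\eta-a\cdot\eta$ for all $a\in G$. In general it does not, and the obstruction is
$$\omega_a=\zeta_a-\eta+a\cdot\eta.$$
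The key point of the paper is that the equation can still be solved approximately, provided $\ell(a)$ is replaced by another word lying above $a$.

\begin{prop}\label{cohomo}
Let $(A,s)=(1,1)$. For every $a\in G$ and every integer $n\geq1$, there is a word of length $\ll n^A$ equal to
$$(\eta-a\cdot\eta+r,\ a),\qquad\text{with }\|r\|_0\ll n^{-1/3}\ep_s.$$
If the action has no invariant field, the same holds with a positive word for $(A,s)=(2D+1,3D+2)$, where $D=\dim G$.
\end{prop}

\begin{proof}
\emph{Step 1: removing the obstruction up to an invariant field.} For $b\in G$, consider the word
$$w_b=\ell(a)\ell(b)\ell(ab)^{-1}=(u_b,e),\qquad u_b=\zeta_a+a\cdot\zeta_b-\zeta_{ab}.$$
We have $\|u_b\|_1\leq3\ep_1$ and $\int u_b\,db=\omega_a$. Let $z_a=\int g\cdot\omega_a\,dg$, which is a $G$-invariant vector field.

For each $g\in G$, choose measurably a minimizing geodesic $c_g:[0,1]\to G$ from $e$ to $g$. Let $b$, $g$ and $j$ be independent random variables, with $b$ and $g$ uniform in $G$ and $j$ uniform in $\{0,\ldots,n-1\}$. Set
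$$p=c_g(j/n),\qquad q=c_g((j+1)/n),\qquad V=q\cdot u_b-p\cdot u_b.$$
This random vector field has three properties.
\begin{itemize}
\item $(V,e)=\ell(q)w_b\ell(q)^{-1}\,\ell(p)w_b^{-1}\ell(p)^{-1}$ is a word of length $10$.
\item $\|V\|_1\leq6\ep_1$, and $\|V\|_0\ll\ep_1/n$ by (\ref{lip}).
\item The sum over $j$ telescopes, so $\E[V]=\frac1n\E[g\cdot u_b-u_b]=\frac1n(z_a-\omega_a)$.
\end{itemize}
Let $V_1,\ldots,V_n$ be independent copies of $V$, and let $r_a=\sum V_i-(z_a-\omega_a)$. At a fixed point $x\in M$, each coordinate of $r_a(x)$ is a sum of $n$ independent centered variables of size $\ll\ep_1/n$. By Hoeffding's inequality, there is $c>0$ such that
$$\mathbb P\big(|r_a(x)|>n^{-1/3}\ep_1\big)\leq2N\exp(-cn^{1/3}).$$
Take an $n^{-2}$-dense subset of $M$ with $\ll n^{2\dim M}$ points. If $n$ is larger than some constant, there is a realization for which $|r_a|\leq n^{-1/3}\ep_1$ on this whole subset. Since $\|r_a\|_1\leq12n\ep_1$, this realization satisfies $\|r_a\|_0\ll n^{-1/3}\ep_1$. For bounded $n$, the same estimate holds for every realization. We have thus found a word of length $10n+1$,
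$$W(a)=(V_1,e)\cdots(V_n,e)\,\ell(a)=(\eta-a\cdot\eta+z_a+r_a,\ a)=(\eta,e)(z_a+r_a,a)(\eta,e)^{-1}.$$

\emph{Step 2: removing the invariant field.} Every element of a compact connected semisimple Lie group is a commutator \cite{Goto}, so we can write $a=[x,y]$. The elements $(z_x,e)$ and $(z_y,e)$ are central in $\mathcal G$. Hence
$$[W(x),W(y)]=(\eta,e)\,[(r_x,x),(r_y,y)]\,(\eta,e)^{-1}=(\eta-a\cdot\eta+r,\ a),$$
with $\|r\|_0\leq2\|r_x\|_0+2\|r_y\|_0$. This proves the first assertion.

\emph{Step 3: removing the inverses.} Assume that there is no invariant field, and let $s=3D+2$. We use the following theorem of Gariboldi and Gigante \cite{GG}. On a closed connected oriented Riemannian manifold of dimension $D$, for every $n\geq1$, there is a family of $O(n^D)$ points whose uniform measure integrates exactly all eigenfunctions of the Laplacian with eigenvalue at most $n^2$. Let $P$ be such a family in $G$, counted with multiplicity. After a translation we may assume that it contains $e$.

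Let $u$ be a $C^s$ vector field and $x\in M$. The function $\phi(g)=(g\cdot u)(x)$ has $C^s$ norm $\ll\|u\|_s$. It has zero mean, because $\int g\cdot u\,dg$ is an invariant field. Let $\phi_n$ be its projection on the eigenvalues at most $n^2$. Then $\sum_{p\in P}\phi_n(p)=0$, and by the Sobolev embedding
$$\|\phi-\phi_n\|_\infty\ll\|\phi-\phi_n\|_{H^D}\ll n^{D-s}\|u\|_s.$$
Therefore
\begin{equation}\label{design}
\Big\|\sum_{p\in P}p\cdot u\Big\|_0\ll n^{2D-s}\|u\|_s.
\end{equation}

Write $\ell(g)\ell(g^{-1})=(y_g,e)$, so that $\|y_g\|_s\leq2\ep_s$. Let $P'$ be the family $P$ with one copy of $e$ removed, and let $J=\sum_{p\in P'}y_p$. Then $(J,e)$ is a positive word of length $\ll n^D$, and $\|J\|_s\ll n^D\ep_s$. For $g\in G$, consider the positive word of length $\ll n^{2D}$
$$w=\prod_{p\in P'}\ell(p)\,(y_g,e)(J,e)\,\ell(p^{-1})=\Big(\sum_{p\in P'}p\cdot(y_g+J)+J,\ e\Big)=(-y_g+\rho,\ e),$$
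where $\rho=\sum_{p\in P}p\cdot(y_g+J)$. By (\ref{design}), $\|\rho\|_0\ll n^{3D-s}\ep_s=n^{-2}\ep_s$. Moreover
$$\ell(g^{-1})\,w=\ell(g)^{-1}(\rho,e).$$
In the word of Step 2, replace each letter $\ell(g)^{-1}$ by the corresponding positive word $\ell(g^{-1})w$. The component in $G$ does not change. The vector field changes by a sum of $\ll n$ translates of such errors $\rho$, hence by $\ll n^{-1}\ep_s$ in $C^0$ norm. The new word is positive and has length $\ll n^{2D+1}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We treat groups and semigroups together, with the corresponding values of $(A,s)$ in Proposition \ref{cohomo}. We set
$$\theta=\frac1{20A},\qquad k=20A(7A+1)s.$$
For groups this gives $k=160$. We assume that $\Gamma\subset\Diff^K(M)$, where $K=k$ or $K=\infty$.

An \emph{approximation of $G$ in $\Gamma$} is a map $\gamma:G\to\Gamma$ such that
$$\ep_j(\gamma)=\sup_{g\in G}d_j(\gamma(g),g)$$
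is finite for every integer $j\leq K$.

\subsection{First conjugation}

\begin{lem}\label{step}
There is $c_3>0$ with the following property. Let $\gamma$ be an approximation of $G$ in $\Gamma$, let $\ep_j=\ep_j(\gamma)$, and let $n\geq1$ satisfy $n^A\ep_1\leq c_3$. Then there are $h\in\Diff^K(M)$ and an approximation $\gamma'$ of $G$ in $h\Gamma h^{-1}$ such that, for every integer $j\leq K$,
$$d_j(h,\Id)\ll_j\ep_j,\qquad\ep_j(\gamma')\ll_jn^A\ep_j,\qquad\ep_0(\gamma')\ll n^{-1/3}\ep_s+n^{2A}\ep_0\ep_1.$$
\end{lem}

\begin{proof}
If $\ep_0=0$ we take $h=\Id$. Otherwise, cut $G$ into finitely many Borel sets of diameter at most $\ep_0$, and replace $\gamma$ on each of them by its value at one point of the set. By (\ref{lip}), we still have $d_j(\gamma(g),g)\ll_j\ep_j$. We can then write $\gamma(g)=\exp\zeta_g\circ g$, where $\zeta_g$ depends measurably on $g$ and $\|\zeta_g\|_j\ll_j\ep_j$.

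Let $\eta=\int\zeta_g\,dg$ and $h=\exp(-\eta)$. Then $\|\eta\|_j\ll_j\ep_j$, which gives the first estimate. For $a\in G$, take the word given by Proposition \ref{cohomo}, and replace each letter $\ell(g)$ by $\gamma(g)$. We obtain an element $F_a$ of $\Gamma$; in the semigroup case, this is because the word is positive. Set $\gamma'(a)=hF_ah^{-1}$. This is a composition of $\ll n^A$ diffeomorphisms, and the corresponding product in $\mathcal G$ is
$$(-\eta,e)(\eta-a\cdot\eta+r,a)(-\eta,e)^{-1}=(r,a),\qquad\|r\|_0\ll n^{-1/3}\ep_s.$$
If $c_3$ is small enough, Lemma \ref{words} applies and gives the other two estimates.
\end{proof}

\subsection{KAM iteration}

Let $\Gamma$ be $\ep$-dense along $G$. By compactness of $G$, there is a map $\gamma_0:G\to\Gamma$ taking finitely many values with $\ep_k(\gamma_0)\leq\ep$. It is an approximation of $G$ in $\Gamma_0=\Gamma$. We set
$$\delta_0=\ep,\qquad\delta_{i+1}=\delta_i^{1+\theta},\qquad n_i=\big\lceil\delta_i^{-1/(3A)}\big\rceil.$$
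Given an approximation $\gamma_i$ of $G$ in $\Gamma_i$, we apply Lemma \ref{step} with $n=n_i$. This gives a diffeomorphism $h_i$ and an approximation $\gamma_{i+1}$ of $G$ in $\Gamma_{i+1}=h_i\Gamma_ih_i^{-1}$.

\begin{lem}\label{induc}
If $\ep$ is small enough, this construction is possible for every $i$, and
$$\ep_0(\gamma_i)\leq\delta_i,\qquad\ep_k(\gamma_i)\leq\delta_i^{-7A}.$$
\end{lem}

\begin{proof}
Both bounds hold for $i=0$. Assume them at rank $i$, and write $\delta=\delta_i$. Proposition \ref{classic}(i) gives
$$\ep_1(\gamma_i)\leq\ep_s(\gamma_i)\ll\delta^{1-(7A+1)s/k}=\delta^{1-\theta}.$$
Since $n_i^A\ll\delta^{-1/3}$, we get $n_i^A\ep_1(\gamma_i)\ll\delta^{2/3-\theta}$. So Lemma \ref{step} applies for small $\ep$, and yields
$$\ep_0(\gamma_{i+1})\ll\delta^{1+\frac1{9A}-\theta}+\delta^{\frac43-\theta},\qquad\ep_k(\gamma_{i+1})\ll\delta^{-7A-\frac13}.$$
We have the strict inequalities $\frac13>\frac1{9A}>2\theta$ and $7A\theta=\frac7{20}>\frac13$. Hence, for small $\ep$, the right-hand sides together with their constants are at most $\delta^{1+\theta}$ and $\delta^{-7A(1+\theta)}$ respectively.
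\end{proof}

\begin{lem}\label{upgrade}
We have $\ep_2(\gamma_i)\ll\delta_i^{1/2}$. If $K=\infty$, then for every $l$ the sequence $\delta_i^{-1/2}\ep_l(\gamma_i)$ is bounded.
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{induc} by interpolation, since $2(7A+1)/k\leq\frac12$. For the second, let $j=(14A+2)l$ and $m_i=\delta_i^{7A}\ep_j(\gamma_i)$. By Lemma \ref{step},
$$m_{i+1}\ll_j\delta_i^{\frac7{20}-\frac13}\,m_i,$$
so the sequence $(m_i)$ is bounded. Interpolating between the orders $0$ and $j$, we bound $\ep_l(\gamma_i)$ by a constant times $\delta_i^{1-(7A+1)l/j}=\delta_i^{1/2}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $l=2$ if $K=k$, and let $l\geq2$ be arbitrary if $K=\infty$. By Lemmas \ref{step} and \ref{upgrade},
$$\sum_id_2(h_i,\Id)\ll\ep^{1/2},\qquad\sum_id_l(h_i,\Id)<\infty.$$
Set $\psi_i=h_{i-1}\circ\cdots\circ h_0$, so that $\Gamma_i=\psi_i\Gamma\psi_i^{-1}$. By Proposition \ref{long}, $d_2(\psi_i,\Id)\ll\ep^{1/2}$ and the sequence $(\psi_i)$ is bounded in $C^l$. Since $\psi_{i+1}-\psi_i=(h_i-\Id)\circ\psi_i$, Proposition \ref{classic}(ii) shows that $\psi_i$ converges in $C^l$ to a map $h$. We have $d_2(h,\Id)\ll\ep^{1/2}$, so $h$ is a diffeomorphism.

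Let $g\in G$. By Lemma \ref{upgrade}, $\gamma_i(g)\to g$ in $\Diff^l(M)$. The diffeomorphisms $(h\psi_i^{-1})\,\gamma_i(g)\,(h\psi_i^{-1})^{-1}$ belong to $h\Gamma h^{-1}$. They converge to $g$, because $\Diff^l(M)$ is a topological group.
\end{proof}

\section{Proof of Theorem \ref{ergo}}

A closed subsemigroup of a compact group is a group, so the positive words in the $R_i$ are dense in $G$. Finitely many of them already form a set which is $\bar\ep/2$-dense along $G$. By continuity of composition, if $\mathcal U$ is small enough, the same words in the $f_i$ form a set which is $\bar\ep$-dense along $G$. So Theorem \ref{main} applies to the group $\Gamma$ generated by the $f_i$, or to the semigroup if there is no invariant field. The properties to be proved are invariant under $C^1$ conjugacy. We may therefore assume that the closure of $\Gamma$ in $\Diff^1(M)$ contains $G$.

The closure of any orbit $\Gamma x$ contains $Gx=M$, which proves minimality. A probability measure invariant under $\Gamma$ is invariant under $G$, so it equals $\vol$.

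Let $E$ be a measurable set such that $\mathbf 1_E\circ\gamma^{-1}\leq\mathbf 1_E$ almost everywhere, for every $\gamma\in\Gamma$. The map $\gamma\mapsto\mathbf 1_E\circ\gamma^{-1}$ is continuous from $\Diff^1(M)$ to $L^1(\vol)$, as one sees by approximating $\mathbf 1_E$ in $L^1$ by continuous functions. Hence $\mathbf 1_E\circ g^{-1}\leq\mathbf 1_E$ almost everywhere, for every $g\in G$. Integrating over $g$ gives $\vol(E)\leq\mathbf 1_E$ almost everywhere, so $\vol(E)$ is $0$ or $1$.\qed

\section{Lyapunov exponents (Theorem \ref{lyap})}

In this section $G$ acts transitively, and all diffeomorphisms are smooth. We denote by $\mathrm{Fl}(M)$ the bundle of complete flags in $TM$.

\subsection{Generalities}

We use the invariance principle in the following form, which is due to Ledrappier, Crauel \cite{Crauel}, and Avila and Viana \cite[Section 3]{AV}. For a random diffeomorphism $f$ of a closed manifold $X$ taking finitely many values, and for an ergodic stationary measure $\mu$,
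$$\E\int_X\ln\frac{df_*\mu}{d\mu}\,df_*\mu\leq\dim X\cdot\max(0,-\lambda_-(\mu)).$$
By Pinsker's inequality, the left-hand side controls the total variation of $f_*\mu-\mu$. This gives the next lemma.

\begin{lem}\label{inv}
If $\mu_n$ are ergodic stationary measures on $X$ with $\liminf\lambda_-(\mu_n)\geq0$, then every weak limit point of $(\mu_n)$ is invariant under all the values of $f$.
\end{lem}

We also need two classical facts about linear groups. The first one is Furstenberg's \cite{Furstenberg}.

\begin{lem}\label{linear}
Let $W$ be a nonzero finite dimensional real vector space, and let $\Lambda$ be a subgroup of $GL(W)$.
\begin{itemize}
\item[(i)] If $\Lambda$ preserves a probability measure on $\mathbb P(W)$, then some nonzero subspace $V$ has a finite $\Lambda$-orbit, and its stabilizer acts on $V$ by similarities for some scalar product.
\item[(ii)] If all eigenvalues of all elements of $\Lambda$ have modulus $1$, then $\Lambda$ preserves a flag of subspaces and scalar products on the successive quotients.
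\end{itemize}
\end{lem}

\begin{proof}
(i) Among the subspaces of positive measure, choose $V$ of minimal dimension, and then of maximal measure. Its orbit is finite. The restriction of the measure to $\mathbb P(V)$ charges no proper subspace, so its stabilizer in $PGL(V)$ is compact by Furstenberg's lemma.

(ii) Passing to the quotients of a maximal invariant flag, we may assume that $\Lambda$ is irreducible. Then $\Lambda$ spans a simple algebra, on which the form $\mathrm{tr}(XY)$ is nondegenerate. This form is bounded on $\Lambda\times\Lambda$. So $\Lambda$ is bounded, and preserves a scalar product.
\end{proof}

\subsection{Construction of an invariant metric flag}

\begin{prop}\label{flag}
Let $\Gamma$ be a subgroup of $\Diff^\infty(M)$ which contains $G$ and preserves a probability measure on $\mathrm{Fl}(M)$. Then $\Gamma$ preserves a metric flag.
\end{prop}

\begin{proof}
We argue by induction on $\dim M$, the case of a point being trivial. Fix $x\in M$. Let $H$ and $\Gamma_x$ be its stabilizers in $G$ and $\Gamma$, and let $\Lambda=\{D_x\gamma:\gamma\in\Gamma_x\}$. Since $\Gamma=G\Gamma_x$, transporting by $G$ a $\Lambda$-invariant flag of $T_xM$, with invariant scalar products on its quotients, gives a $\Gamma$-invariant metric flag. By Lemma \ref{linear}(ii), it is enough to prove that the eigenvalues of the elements of $\Lambda$ have modulus $1$.

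To prove this, we may replace $\Gamma$ by a finite index subgroup. We may also replace $G$ and $M$ by their universal covers, which are compact, and $\Gamma$ by the group of all its lifts. So we assume that $G$ and $M$ are simply connected, and hence that $H$ is connected.

\emph{An invariant distribution.} The invariant measure projects to a $G$-invariant measure on $M$, which must be $\vol$. Hence $|\det|=1$ on $\Lambda$. Its conditional measures on the fibers can be chosen $G$-equivariant, and they then depend continuously on the base point. So they are $\Gamma$-equivariant at every point, and $\Lambda$ preserves a probability measure on $\mathbb P(T_xM)$.

Let $V_x$ be the subspace given by Lemma \ref{linear}(i). As $H$ is connected, it fixes each of the finitely many subspaces in the orbit of $V_x$. These subspaces therefore extend to $G$-invariant distributions. Each element of $\Gamma$ permutes them, and the permutation does not depend on the point since $M$ is connected. After passing to a finite index subgroup, $\Gamma$ preserves a nonzero distribution $V$, and $\Lambda$ acts on $V_x$ by similarities.

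\emph{An invariant fibration.} Define $V^1=V$ and $V^{j+1}=V^j+[V,V^j]$. These distributions are $\Gamma$-invariant, and in particular have constant rank. For large $j$, $V^j$ is tangent to a $\Gamma$-invariant foliation $\mathcal F$. Its leaves are the sets $gL/H$, where $L$ is a connected Lie subgroup of $G$ containing $H$. The closures of the leaves are the fibers of the map $M\to B=G/\overline L$. Let $Y=\overline L/H$ be the fiber through $x$.

The group $\Gamma$ permutes the fibers, so it acts smoothly on $B$. A complete flag of $TM$ projects to a complete flag of $TB$ once repetitions are removed, so $\Gamma$ preserves a probability measure on $\mathrm{Fl}(B)$. As $\dim B<\dim M$, the induction hypothesis shows that $\Gamma$ preserves a metric flag on $B$.

Now fix $\gamma\in\Gamma_x$. We examine $D_x\gamma$ on the three quotients of the filtration $T_x\mathcal F\subset T_xY\subset T_xM$.

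\emph{On $T_xM/T_xY$.} This is a tangent space of $B$, so the eigenvalues have modulus $1$.

\emph{On $T_xY/T_x\mathcal F$.} Because of the metric flag, the derivatives of $\gamma^n$ on $B$ grow at most polynomially in $|n|$. Hence the eigenvalues of $\gamma$ on $H^2(B,\R)$ have modulus $1$. The spaces $M$ and $B$ are simply connected, so the boundary map $H_2(B,\mathbb Z)=\pi_2(B)\to\pi_1(Y,x)$ is onto, and it commutes with $\gamma$. Thus the eigenvalues of $\gamma$ on $H^1(Y,\R)$ have modulus $1$.

Let $\mathfrak l$ and $\bar{\mathfrak l}$ be the Lie algebras of $L$ and $\overline L$. By density, $\overline L$ normalizes $\mathfrak l$. So $L$ acts trivially on $\bar{\mathfrak l}/\mathfrak l$, and by density again so does $\overline L$. This means that
\begin{equation}\label{malcev}
[\bar{\mathfrak l},\bar{\mathfrak l}]\subset\mathfrak l.
\end{equation}
A basis of $(\bar{\mathfrak l}/\mathfrak l)^*$ therefore defines closed $1$-forms $\alpha_1,\ldots,\alpha_t$ on $Y$, which are independent at every point and have common kernel $T\mathcal F$. A nontrivial linear combination of them has no zero, so it is not exact, and their classes in $H^1(Y,\R)$ are independent. We can write $\gamma^*\alpha_i=\sum_ja_{ij}\alpha_j$ for some functions $a_{ij}$. Since these forms are closed, the $a_{ij}$ are constant along the leaves, which are dense in $Y$. So they are constant. The matrix $(a_{ij})$ then represents both the action of $\gamma$ on $(T_xY/T_x\mathcal F)^*$ and its action on a subspace of $H^1(Y,\R)$. Its eigenvalues thus have modulus $1$.

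\emph{On $T_x\mathcal F$.} Let $\kappa$ be the ratio of the similarity $D_x\gamma|_{V_x}$. Iterated brackets define equivariant surjections $V_x^{\otimes j}\to V^j_x/V^{j-1}_x$. So each eigenvalue on $T_x\mathcal F$ has modulus $\kappa^j$ for some $j\geq1$. Since $|\det D_x\gamma|=1$, the two previous cases force $\kappa=1$. This completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{lyap}}

By Theorem \ref{main}, after a smooth conjugation we may assume that the closure $\Gamma$ of the group generated by the $f_i$ in $\Diff^\infty(M)$ contains $G$.

\emph{The dichotomy.} If the $f_i$ preserve a metric flag, then the derivatives of their compositions, and of the inverses, grow at most polynomially with the length. All exponents then vanish, and (a) fails.

Conversely, assume that (a) fails. There are ergodic stationary measures $\mu_n$ with $\liminf\lambda_-(\mu_n)\geq0$. By Lemma \ref{inv}, $\Gamma$ preserves a probability measure on $M$, which must be $\vol$. So the exponents of $\mu_n$ add up to $0$, and hence they all tend to $0$. Lift each $\mu_n$ to an ergodic stationary measure on $\mathrm{Fl}(M)$. The exponents of this lift are those of $\mu_n$, together with the exponents along the fibers. The latter are at most the difference between the extreme exponents of $\mu_n$ in absolute value, so they also tend to $0$. Lemma \ref{inv}, applied to $X=\mathrm{Fl}(M)$, gives a probability measure invariant under the $f_i$, hence under $\Gamma$. By Proposition \ref{flag}, $\Gamma$ preserves a metric flag, and (b) holds.

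\emph{The primitive case.} Isometries clearly satisfy (b). Conversely, if (b) holds, we have just seen that $\Gamma$ preserves a metric flag. The brackets of its first distribution $\mathcal D_1$ generate a $G$-invariant foliation, so they span $TM$ by primitivity. By Chow's theorem, the metric on $\mathcal D_1$ defines a $\Gamma$-invariant distance which induces the topology of $M$. Hence the closure $Q$ of $\Gamma$ in $\mathrm{Homeo}(M)$ is compact.

A compact group acting faithfully and transitively on a connected manifold is a Lie group \cite{MZ}. The morphism $G\to Q$ is continuous, hence smooth. So the $G$-equivariant bijection $M=G/H\to Q/Q_x$ is a diffeomorphism, and $Q$ acts smoothly on $M$. Averaging over $Q$ gives a Riemannian metric invariant under $G$ and under the $f_i$.

\emph{The non primitive case.} A nontrivial invariant foliation of $M=G/H$ corresponds to an $\mathrm{Ad}(H)$-invariant subalgebra $\mathfrak l$ lying strictly between the Lie algebras of $H$ and $G$. Let $L$ be the associated connected subgroup. Since $G$ is semisimple, (\ref{malcev}) shows that $\overline L\neq G$. We obtain an equivariant fibration $\pi:M\to B=G/H\overline L$ whose base and fibers have positive dimension.

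Elements of prime order are dense in $G$. So we can choose $R\in G$ arbitrarily close to $R_1$, of prime order $q$, and acting nontrivially on $B$. Let $U\subset B$ be a small open set such that $U,RU,\ldots,R^{q-1}U$ are disjoint and their union is not dense. Choose a smooth map $\chi:B\to G$, arbitrarily close to the constant $e$ and equal to $e$ outside $U$, such that $\chi(b)$ fixes $b$ for every $b$ and acts nontrivially on $\pi^{-1}(b)$ for some $b$. Such a map is obtained from a local section of $G\to B$, a small element of $\mathfrak l$ and a bump function. Set
$$\varphi(y)=\chi(\pi(y))\,y,\qquad f_1=R\circ\varphi,\qquad f_i=R_i\quad(i\geq2).$$
These diffeomorphisms are isometric along the fibers and project to isometries of $B$, so they satisfy (b). The map $f_1^q$ coincides with $\varphi$ on $\pi^{-1}(U)$, so it is not the identity. However, it is the identity on a nonempty open set. No isometry of a connected Riemannian manifold has both properties, and both are invariant under topological conjugacy.\qed

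\section{Appendix: $C^k$ estimates}\label{app}

Proposition \ref{classic} follows from the standard tame estimates, for which we refer to \cite[Part II, Section 2]{Hamilton}. Point (i) is the interpolation inequality. For $j\geq1$ and $\varphi$ in a small $C^1$ neighborhood of $\Id$, the tame estimates for composition and inversion read
$$\|u\circ\varphi\|_j\ll_j\|u\|_j+\|u\|_1\|\varphi\|_j,\qquad\|\varphi^{-1}\|_j\ll_j1+\|\varphi\|_j.$$
Since $\|\varphi\|_j\ll_j1+\|v\|_j$, the first one gives the $C^j$ bound in (ii). The $C^0$ bound is the mean value inequality. Point (iii) follows from these bounds and the identity $\varphi^{-1}-\Id=-v\circ\varphi^{-1}$. Finally, $\zeta(x)$ and $v(x)$ are obtained from one another by fixed smooth maps, depending on $x$, which are tangent to the identity of $T_xM$ at $0$. Point (iv) thus follows from Taylor's formula and the tame estimate for composition on the left by a fixed smooth map.

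\begin{proof}[Proof of Proposition \ref{long}]
Write $\varphi_i\circ\cdots\circ\varphi_1=\Id+w_i$, with $w_0=0$. Then
$$w_i=w_{i-1}+v_i\circ(\Id+w_{i-1}).$$
In particular $\|w_i\|_0\leq\sum_{t\leq i}\|v_t\|_0$. For $j\geq1$, as long as $\|w_{i-1}\|_1\leq c_0$, Proposition \ref{classic}(ii) gives a constant $C_j$ such that
$$\|w_i\|_j\leq(1+C_j\|v_i\|_1)\|w_{i-1}\|_j+C_j\|v_i\|_j.$$
By induction,
$$\|w_i\|_j\leq C_je^{C_jc_1}\sum_{t\leq i}\|v_t\|_j.$$
Choose $c_1$ so that $C_1e^{C_1c_1}c_1\leq c_0$. The case $j=1$ then shows that the condition $\|w_i\|_1\leq c_0$ holds for all $i$, and the first estimate follows. For the second one, we write
$$w_L-\sum_iv_i=\sum_i\big(v_i\circ(\Id+w_{i-1})-v_i\big).$$
By Proposition \ref{classic}(ii), the term of index $i$ has $C^0$ norm $\ll\|v_i\|_1\sum_t\|v_t\|_0$.
\end{proof}

\end{document}
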